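# A Dichotomy for the Low-Temperature Entropy of Quantum Spin Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how fast the entropy density $s(T)$ of a translation-invariant quantum spin chain with finite-range interactions can vanish at low temperature. Gapped chains are expected to have exponentially small entropy, and gapless chains to obey $s(T)\sim T^{1/z}$ with $z\ge1$. We prove that, up to logarithmic factors, nothing lies in between. If $\int_0^1\sqrt{s(T)/T}\,dT/T$ is finite, then $s(T)$ is exponentially small. The rings of all lengths then have a uniform gap above a bounded number of levels, and every periodic ground state of the infinite chain has a spectral gap. In particular, no power law $s(T)\asymp T^\alpha$ with $\alpha>1$ can occur. We assume neither frustration-freeness, reflection positivity, uniqueness of the ground state, nor any property of correlation functions.

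## 1 Introduction

The heat capacity of a cold quantum system records the density of its low-lying excitations. In one dimension, two kinds of behaviour are familiar. A chain whose excitations have a gap $\Delta$ typically has an entropy density of order $e^{-\Delta/T}$. A critical chain has $s(T)\sim T^{1/z}$, where the dynamical exponent $z$ equals one at a conformal point [1] and two for the isotropic ferromagnet.

One does not expect a law such as $s(T)\sim T^2$. If the excitations are particles, this would require a dispersion relation $|k|^{1/2}$. The group velocity would be unbounded, in conflict with the Lieb–Robinson bound [15]. However, a general spin chain has no known particle description, and bounded velocity is not sufficient by itself. Random chains in a Griffiths phase obey the Lieb–Robinson bound and yet have continuously variable exponents [8]. A proof must therefore exclude rare low-energy degrees of freedom which a translation-invariant chain might generate for itself. Such chains can be complicated enough to make the existence of a gap undecidable [4].

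The rigorous results known to us need additional structure.

- For frustration-free systems, Knabe's method [12] and its refinements [10, 14] show that the gap of a gapless model closes at least as fast as $L^{-2}$ on open regions of size $L$.
- For general Hamiltonians, exponential clustering [11] gives $z\ge1$ for the finite-size gap, provided that ground state correlations are assumed to decay no faster than a power; see [18]. This says nothing about the number of excitations per unit length.
- The recent proof of the Haldane gap [19], and its extension by Lu [16], certify gaps in frustrated chains by means of reflection positivity.

On the thermodynamic side, Brandão and Cramer [5] bounded ground state entanglement under the hypothesis of an exponential or a power-law heat capacity. They asked which Hamiltonians display these two behaviours, and noted that the first is used experimentally as the signature of a gap.

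Our aim is to determine what can happen for an arbitrary translation-invariant chain. We show that an entropy vanishing slightly faster than $T$ forces both a gap and an exponential law.

The result is stated in Sect. 2, together with two facts on which its proof rests. Sect. 3 shows that a ring in a low-energy state can be cut into two rings with little change of energy. In Sect. 4 we iterate this operation to obtain a gap, and in Sect. 5 we apply it to Gibbs states. The two facts are proved in Sect. 6, and Sect. 7 summarises what has been shown and what remains open.

## 2 The dichotomy

### 2.1 Setting and a motivating example

Let $h$ be a self-adjoint operator on $\mathbb C^q\otimes\mathbb C^q$, where $q\ge2$. The ring of length $L\ge2$ has Hamiltonian and partition function
$$
H_L=\sum_{x\in\mathbb Z/L\mathbb Z}h_{x,x+1},\qquad Z_L(\beta)=\operatorname{Tr}e^{-\beta H_L}.
$$
We add a constant to $h$ so that the ground state energy per site tends to zero as $L\to\infty$, and choose units with $\|h\|\le1$. Positive constants $C,c$ depend only on $h$ and may change from line to line.

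The pressure $p(\beta)=\lim_L L^{-1}\log Z_L(\beta)$ is nonnegative, convex and nonincreasing, with $p(0)=\log q$. It is real analytic [3], and hence strictly positive. The entropy density at temperature $T=1/\beta$ is $s(T)=p(\beta)-\beta p'(\beta)$, and convexity gives
$$
p(\beta)\le s(1/\beta)\le 2p(\beta/2). \tag{2.1}
$$

As an illustration, the XX chain in a field $\mu$ has, in suitable units,
$$
p(\beta)=\int_{-\pi}^{\pi}\frac{dk}{2\pi}\log\left(1+e^{-\beta|\mu-\cos k|}\right).
$$
Its entropy is of order $T$ for $|\mu|<1$, of order $T^{1/2}$ for $|\mu|=1$, and exponentially small for $|\mu|>1$. No Lipschitz dispersion relation could give an intermediate law, because a single zero already contributes a multiple of $T$.

### 2.2 Statement of the result

By a *periodic ground state* we mean a periodic state $\omega$ of the infinite chain with zero energy density. In its GNS representation, the dynamics is generated by an operator $H_\omega\ge0$ which annihilates the cyclic vector [6, Sect. 6.2.7].

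**Theorem.** *Suppose that*
$$
\int_0^1\sqrt{\frac{s(T)}{T}}\;\frac{dT}{T}<\infty . \tag{2.2}
$$
*Then there are constants $C,\Delta>0$ for which the following hold.*

**(I)** *$s(T)\le Ce^{-\Delta/T}$ for all $T>0$.*

**(II)** *For every $L$, the operator $H_L$ has at most $C$ eigenvalues below $\Delta$, counted with multiplicity, and they all lie in $[-C/L,C/L]$. For every sufficiently large $m$, such eigenvalues occur for some $L\in[m,Cm]$.*

**(III)** *For every periodic ground state $\omega$, the operator $H_\omega$ has no spectrum in $(0,\Delta)$.*

Some remarks will indicate the scope of these statements.

1. If a chain is gapless, in the sense that (II) or (III) fails for every choice of constants, then the integral (2.2) diverges. Consequently
$$
\limsup_{T\to0}\frac{s(T)\,|\log T|^a}{T}=\infty\qquad\text{for every }a>2. \tag{2.3}
$$
By [2], this applies for instance to every rotation-invariant chain of half-odd-integer spins with a unique infinite-volume ground state.

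2. No chain has $s(T)=T^{\alpha+o(1)}$ with $1<\alpha<\infty$. In the absence of residual entropy, the same is true of the specific heat $Ts'(T)$. The XX chain shows that the exponent one is optimal.

3. Degenerate and symmetry-breaking ground states are allowed. The last sentence of (II) cannot hold for every $L$, as one sees from the Ising antiferromagnet on odd rings.

4. An interaction of range $R$ is brought to the above form by grouping $R$ sites. Statement (II) then refers to lengths divisible by $R$.

### 2.3 Two facts

Call a state $\sigma$ on $n$ consecutive sites *stationary* if its restrictions to the first and last $n-1$ sites coincide. Write $\sigma(h)$ for its energy per bond and $S_\sigma(r)$ for the entropy of $r$ consecutive sites. By strong subadditivity, $S_\sigma(r)$ is concave in $r$. The standard results of quantum information theory used below can be found in [22].

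The following will be proved in Sect. 6. Only the second uses (2.2).

**(A)** *There is a constant $C_0$ such that, for every $r\ge2$, some self-adjoint operator $a$ on $r-1$ sites satisfies*
$$
k:=h_{1,2}+a\otimes1-1\otimes a+C_0r^{-2}\ \ge\ 0\qquad\text{on }r\text{ sites}. \tag{2.4}
$$

**(B)** *There are numbers $\vartheta(r)\to0$, defined for $r=3,9,27,\dots$, with the following property. If $n\ge3r$, $\Lambda\ge1$, and $\sigma$ is stationary on $n$ sites with $\sigma(h)\le\Lambda n^{-2}$, then*
$$
S_\sigma(n)-S_\sigma(r)\le\Lambda\,\vartheta(r). \tag{2.5}
$$

We write $k_x$ for the translate of $k$ beginning at $x$. When $k_x$ is summed over an interval, the terms involving $a$ cancel except at the two ends. No bound on $\|a\|$ will be needed. Summing around a ring with $r=L$ gives
$$
H_L\ge-C_0/L. \tag{2.6}
$$
From (B) with $r=3$ and $\Lambda=1$ we obtain a constant $S_*$ such that
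$$
\sigma(h)\le n^{-2}\quad\Longrightarrow\quad S_\sigma(n)\le S_* \tag{2.7}
$$
for all stationary $\sigma$ on $n$ sites. We assume (2.2) throughout Sects. 3–5, and put $\delta=\tfrac12e^{-S_*}$.

## 3 Cutting and joining rings

Let $H$ be the Hamiltonian of one ring, or of two uncoupled rings. Given distant sites $x$ and $y$, set
$$
H'=H+D,\qquad D=h_{x,y+1}+h_{y,x+1}-h_{x,x+1}-h_{y,y+1}.
$$
If $x$ and $y$ lie on the same ring, this reconnection cuts it into two rings. Otherwise it joins the two rings into one. Let $P_E$ and $P'_{E'}$ be the eigenprojections of $H$ and $H'$. Let $F$ be the unitary exchanging the sites $x+i$ and $y+i$ for $1\le i\le\ell$.

**Proposition 3.1.** *Let $\ell\ge10$, and suppose that $[x-4\ell,x+4\ell]$ and $[y-4\ell,y+4\ell]$ are disjoint proper arcs. Let $\rho$ be a state commuting with $H$, whose restriction to each ring is translation-invariant with energy per site at most $\ell^{-2}$. If $\operatorname{Tr}\rho F\ge\delta$, then*
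$$
\sum_{|E-E'|\le C/\ell}\operatorname{Tr}\rho P_EP'_{E'}\ \ge\ \delta^2/8 . \tag{3.1}
$$

Thus the reconnection changes the energy by only $O(1/\ell)$ with a probability bounded below. In the language of [7], $F$ is a pair of twist fields. As in proofs of exponential clustering [11], we shall combine locality with positivity of the energy. Since $\rho$ is not a ground state, the positivity has to be supplied locally, by (A).

We use the Lieb–Robinson bound in the following form.

**Lemma 3.2.** *Let $D$ be self-adjoint, with $\|D\|\le4$, and supported on at most four sites of a union of rings. Let $X$ be the set of sites within distance $\ell\ge1$ of these. Suppose that each of $H_1,H_2$ consists of one self-adjoint term of norm at most one per bond, plus an arbitrary self-adjoint operator acting outside $X$. If their terms inside $X$ agree, then for all real $t$*
$$
\left\|e^{-it(H_1+D)}e^{itH_1}-e^{-it(H_2+D)}e^{itH_2}\right\|\le C\sqrt{|t|/\ell}. \tag{3.2}
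$$

*Proof.* The two unitaries solve $\dot V_j=-iV_jD_j(t)$, where $D_j(t)=e^{-itH_j}De^{itH_j}$. Compare $D_j(t)$ with the evolution of $D$ under the terms inside $X$. In Duhamel's formula only the bonds leaving $X$ contribute, and there are at most eight of them. The Lieb–Robinson bound [15] therefore gives $\|D_1(t)-D_2(t)\|\le Ce^{C|t|-\ell}$. For $|t|\le c\ell$ the left side of (3.2) is then at most $C|t|e^{-\ell/2}$. For larger $|t|$ we use the trivial bound 2. ∎

*Proof of Proposition 3.1.* Define
$$
G(t)=\operatorname{Tr}\rho\,Fe^{-itH'}e^{itH}.
$$
We first show that $G$ is nearly real. Let $\tilde D$ be the reconnection at $x+\ell$ and $y+\ell$. Then $FHF=H+\tilde D+D$ and $FH'F=H+\tilde D$. By Lemma 3.2, applied with distance $\lfloor\ell/2\rfloor$, the operator $Fe^{-itH'}e^{itH}$ is within $C\sqrt{|t|/\ell}$ of
$$
Fe^{-it(H+\tilde D+D)}e^{it(H+\tilde D)}=e^{-itH}e^{itH'}F,
$$
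which is its adjoint. Hence $|\operatorname{Im}G(t)|\le C\sqrt{|t|/\ell}$.

Next, take $r=\ell$ in (A), and let $K$ be the sum of $k_z$ over all $z$ within distance $3\ell$ of $x$ or $y$. Then $K\ge0$ and $\operatorname{Tr}\rho K\le C/\ell$. Moreover $K+D\ge0$, since it is the same sum formed along the two reconnected arcs. Put
$$
g(\zeta)=\operatorname{Tr}\rho\,Fe^{-\zeta(K+D)}.
$$
By Lemma 3.2 we may replace $H$ by $K$, and $H'$ by $K+D$, in the definition of $G$. Also,
$$
\|(e^{itK}-1)\rho^{1/2}\|_{\rm HS}^2\le2|t|\operatorname{Tr}\rho K .
$$
It follows that
$$
|G(t)-g(it)|+|\operatorname{Im}g(it)|\le C\sqrt{|t|/\ell}. \tag{3.3}
$$

Now $g$ is a finite linear combination of functions $e^{-\zeta E}$ with $E\ge0$. For such $E$, and for $b>0$,
$$
1-e^{-bE}=\frac2\pi\int_0^\infty\frac{b^2\sin Et}{t(b^2+t^2)}\,dt .
$$
Therefore
$$
\operatorname{Re}\big(g(0)-g(b)\big)=\frac1\pi\int_0^\infty\frac{b^2\operatorname{Im}\big(g(-it)-g(it)\big)}{t(b^2+t^2)}\,dt\le C\sqrt{b/\ell}.
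$$
On the other hand, $g(b)$ is the integral of $g(it)$ against the Poisson kernel $b/(\pi(b^2+t^2))$. Using (3.3) once more, and $g(0)\ge\delta$, we find
$$
\Big|\sum_{E,E'}e^{-b|E-E'|}\operatorname{Tr}\rho FP'_{E'}P_E\Big|
=\Big|\int\frac{b\,G(t)\,dt}{\pi(b^2+t^2)}\Big|\ge\delta-C\sqrt{b/\ell}.
$$
Choose $b=c\ell$ so that the right side is at least $\delta/2$.

With $v_E=P_E\rho^{1/2}$, the trace on the left is the Hilbert–Schmidt inner product of $P'_{E'}Fv_E$ and $P'_{E'}v_E$. The squared norms of the former vectors sum to one. By Cauchy–Schwarz,
$$
\sum_{E,E'}e^{-2b|E-E'|}\operatorname{Tr}\rho P_EP'_{E'}\ge\delta^2/4 .
$$
The traces here are nonnegative and sum to one. Discarding the terms with $e^{-2b|E-E'|}<\delta^2/8$ gives (3.1). ∎

The hypothesis on $F$ can always be met if we have enough intervals to choose from.

**Lemma 3.3.** *There is an integer $N\ge2$, depending only on $S_*$, with the following property. If $N$ systems have a joint state with equal marginals $\sigma$, and $S(\sigma)\le S_*$, then the exchange $F_{ij}$ of some pair has expectation at least $\delta$.*

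*Proof.* For $R>1$, let $\Pi$ be the spectral projection of $\sigma$ on $[1/R,1]$. Its rank is at most $R$, and
$$
\operatorname{Tr}\sigma(1-\Pi)\le S_*/\log R,\qquad \tau:=\operatorname{Tr}\Pi\sigma^2\ge e^{-S_*}-1/R .
$$
Let $e_{\mu\nu}$ be matrix units on the range of $\Pi$, and put $X_{\mu\nu}=\sum_ie_{\mu\nu}^{(i)}$. Then
$$
N^2\tau=\sum_{\mu,\nu}|\langle X_{\mu\nu}\rangle|^2\le\sum_{\mu,\nu}\langle X_{\mu\nu}X_{\mu\nu}^*\rangle\le NR+\sum_{i\ne j}\langle F_{ij}\Pi_i\Pi_j\rangle .
$$
If $N\tau\ge R$, some pair has $\langle F_{ij}\Pi_i\Pi_j\rangle\ge\tau-R/N$. Since $F_{ij}$ commutes with $\Pi_i\Pi_j$, this pair satisfies
$$
\langle F_{ij}\rangle\ge e^{-S_*}-\frac1R-\frac RN-\frac{2S_*}{\log R}.
$$
It suffices to take first $R$, and then $N$, large. ∎

## 4 The spectrum of a ring

In this section we find constants $M,\Delta_1>0$ such that
$$
\operatorname{spec}H_L\cap[M/L,\Delta_1)=\emptyset\qquad\text{for all }L. \tag{4.1}
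$$
We first exclude eigenvalues of order $1/L$. We then show that any other small eigenvalue would produce one of these on a shorter ring.

### 4.1 Energies of order $1/L$

**Proposition 4.1.** *There is $M_0\ge1$ such that, whenever $M_0\le M<M'$, only finitely many $H_L$ have an eigenvalue in $[M/L,M'/L]$.*

*Proof.* Suppose that such eigenvalues $E$ exist along a sequence $L\to\infty$. Let $\rho$ be the normalised eigenprojection, which is translation-invariant. Passing to a subsequence, we may assume that its restrictions to fixed intervals converge to those of a translation-invariant state $\omega$ on $\mathbb Z$. Clearly $\omega(h)=0$.

We claim that the convergence persists on $n=\lfloor0.9L\rfloor$ sites:
$$
\|\rho_{[1,n]}-\omega_{[1,n]}\|_1\to0. \tag{4.2}
$$
Let $\sigma$ be the mean of these two restrictions, and put $\chi=S_\sigma-\frac12S_\rho-\frac12S_\omega$. Fix a power $r$ of three. For large $L$ we have $3r\le n\le L-r$. Weak monotonicity, applied to two intervals of length $n$ displaced by $r$, then gives $S_\rho(n)\ge S_\rho(r)$ and $S_\omega(n)\ge S_\omega(r)$. Since $\sigma(h)\le M'n^{-2}$, Pinsker's inequality and (B) give
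$$
\tfrac18\|\rho_{[1,n]}-\omega_{[1,n]}\|_1^2\le\chi(n)\le\chi(r)+M'\vartheta(r).
$$
Here $\chi(r)\to0$ as $L\to\infty$. Letting $r\to\infty$ afterwards proves (4.2).

Now use (A) with range $\lfloor L/20\rfloor$, and denote the additive constant in (2.4) by $\varepsilon\le CL^{-2}$. Divide the ring into four consecutive arcs $J_1,\dots,J_4$, whose lengths differ by at most one. Put $K_i=\sum_{x\in J_i}k_x$ and
$$
X=H_L+L\varepsilon=\sum_iK_i,\qquad X_0=K_2+K_4,\qquad X_1=X_0+K_1,\qquad X_2=X_0+K_3 .
$$
We use the decomposition of Haah, Hastings, Kothari and Low [23], in the form
$$
\left\|e^{-itX}-e^{-itX_1}e^{itX_0}e^{-itX_2}\right\|\le C\sqrt{|t|/L}. \tag{4.3}
$$

To verify it, let $D$ be the sum of the two bond terms at the midpoints of $J_2$ and $J_4$. These bonds separate the ring into two halves, and we may write
$$
X-D=A+B,\quad X_1-D=A+B',\quad X_0-D=A'+B',\quad X_2-D=A'+B,
$$
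with $A,A'$ acting on one half and $B,B'$ on the other. For large $L$, all uncancelled terms involving $a$ lie farther than $L/20$ from $D$. By Lemma 3.2 there is therefore a single unitary $V$ such that
$$
\|e^{-itY}-Ve^{-it(Y-D)}\|\le C\sqrt{|t|/L}\qquad\text{for }Y=X,X_0,X_1,X_2 .
$$
After these substitutions, the two operators in (4.3) are equal.

Finally, set $t=\pi/E\le\pi L/M$. Each $Y\in\{X_1,X_2,K_2,K_4\}$ is nonnegative and is supported on an arc of at most $n$ sites. By (4.2),
$$
\|(e^{\pm itY}-1)\rho^{1/2}\|_{\rm HS}^2=\omega(2-2\cos tY)+o(1)\le2tL\varepsilon+o(1)\le C/M+o(1).
$$
The operators $K_2$ and $K_4$ commute, so (4.3) and the triangle inequality give
$$
|e^{-it(E+L\varepsilon)}-1|=\|(e^{-itX}-1)\rho^{1/2}\|_{\rm HS}\le CM^{-1/2}+o(1).
$$
The left side is at least $2-C/M$. As the constants do not depend on $M$ or $M'$, this is impossible for large $M$. ∎

### 4.2 Descent to shorter rings

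Fix a large $M\ge M_0$. Let $E\le1$ be an eigenvalue of $H_L$ with $\lambda:=EL>6NM$, and let $\rho$ be its normalised eigenprojection.

Put $\ell=\lfloor L/\sqrt\lambda\rfloor$, so that the energy per site is at most $\ell^{-2}$. Since $L/\sqrt\lambda=\sqrt\lambda/E\ge\sqrt M$, a large choice of $M$ ensures that
$$
\ell\ge10,\qquad \lfloor L/N\rfloor\ge L/(2N)\ge10\ell .
$$
Place $N$ intervals of length $\ell$ on the ring at spacing $\lfloor L/N\rfloor$. By (2.7) and Lemma 3.3, two of them satisfy the hypotheses of Proposition 3.1. We obtain lengths $L_1+L_2=L$, both at least $L/(2N)$, and eigenvalues $E_i$ of $H_{L_i}$ with
$$
|E_1+E_2-E|\le C/\ell\le CE\lambda^{-1/2}.
$$
Label these so that $E_1\ge E_2$. By (2.6), $E_2\ge-CE/\lambda$. For $M$ large we conclude that
$$
\frac E3\le E_1\le E\left(1+C\lambda^{-1/2}\right),\qquad
\frac{\lambda}{6N}\le E_1L_1\le\left(1-\frac1{4N}\right)\lambda . \tag{4.4}
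$$

Now start from any eigenvalue $E\in[M/L,1/2]$, and repeat this step as long as $\lambda>6NM$. The successive values of $\lambda$ decrease geometrically and remain at least $M$. At every stage, the product of the factors $1+C\lambda^{-1/2}$ is therefore at most $\exp(CM^{-1/2})\le2$. In particular, the energy never exceeds one, so each step is legitimate.

The process ends with a ring of length $L_*$ and an eigenvalue $E_*\le2E$ such that $M\le E_*L_*\le6NM$. Proposition 4.1 bounds $L_*$ by a constant $L_0$, whence $E\ge M/(2L_0)$. This proves (4.1), with $\Delta_1=\min\{1/2,M/(2L_0)\}$.

## 5 Partition functions and ground states

### 5.1 Comparison of a ring with the infinite chain

**Proposition 5.1.** *There are $\beta_0>0$ and $0<c_0\le1$ such that, for $\beta\ge\beta_0$,*
$$
Z_L(\beta)\le c_0^{-1}e^{Lp(\beta)}\qquad\text{for all }L\ge\beta. \tag{5.1}
$$
*Moreover, for every integer $m\ge\beta$,*
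$$
Z_L(\beta)\ge c_0\,e^{Lp(\beta)}\qquad\text{for some }L\in[m,Nm]. \tag{5.2}
$$

*Proof.* Suppose that $L\ge\beta$ and $Z_L(\beta)\ge1$. Let $\rho$ be the Gibbs state of the ring and $u$ its energy per site. We first show that $u\le C\beta^{-2}$.

Fix $r$ with $\vartheta(r)\le1/2$, and take $\beta$ so large that $n=\lfloor\beta\rfloor\ge3r$. We have $S(\rho)\ge\beta Lu$, and hence $S_\rho(n)\ge\beta nu$ by concavity. If $n^2u\ge1$, then (B) gives
$$
n^2u\le S_\rho(n)\le r\log q+\tfrac12n^2u .
$$
This proves the claim. For suitable $c\le1/10$ and $\beta_0$, the integer $\ell=\lfloor c\beta\rfloor$ thus satisfies $\ell\ge10$ and $u\le\ell^{-2}$.

Whenever Proposition 3.1 applies to a Gibbs state with this $\ell$, it yields
$$
\frac{\operatorname{Tr}e^{-\beta H'}}{\operatorname{Tr}e^{-\beta H}}
=\sum_{E,E'}e^{-\beta(E'-E)}\operatorname{Tr}\rho P_EP'_{E'}\ge\frac{\delta^2}8e^{-C\beta/\ell}\ge c_0 . \tag{5.3}
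$$

Apply this first to two copies of the ring. The expectation of $F$ is then $\operatorname{Tr}\rho_{[1,\ell]}^2\ge e^{-S_*}$, so $Z_{2L}\ge c_0Z_L^2$. If $c_0Z_L\ge1$, we may iterate to obtain $c_0Z_{2^jL}\ge(c_0Z_L)^{2^j}$, and (5.1) follows as $j\to\infty$. If $c_0Z_L<1$, then (5.1) holds because $p\ge0$.

For (5.2), note that $Z_L\ge1$ for all sufficiently large $L$, since $p(\beta)>0$. On such a ring, with $L\ge Nm$, apply Lemma 3.3 to $N$ intervals of length $\ell$ at spacing $m$. Then (5.3) gives
$$
Z_L\le c_0^{-1}Z_{m'}Z_{L-m'}\qquad\text{for some }m'\in\{m,2m,\dots,(N-1)m\}.
$$
Let $\bar p$ be the largest of the numbers $\frac1{m'}\log(Z_{m'}/c_0)$ for $m'$ in this set. Iteration shows that $Z_Le^{-L\bar p}$ is bounded in $L$. Thus $p\le\bar p$, which is (5.2). ∎

### 5.2 Proof of (I) and (II)

By (2.1) and (2.2), the decreasing function $\sqrt{p(\beta)/\beta}$ is integrable. Hence $\beta p(\beta)\to0$ as $\beta\to\infty$.

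Taking $\beta=L$ in (5.1), we find that $Z_L(L)$ is bounded. The number of eigenvalues below $M/L$ is therefore at most a constant $n_0$. Together with (2.6) and (4.1), this proves the first part of (II).

For the second part, take $\beta=m$ in (5.2), so that $Z_L(m)\ge c_0$ for some $L\in[m,Nm]$. The eigenvalues in $[\Delta_1,\infty)$ contribute at most $e^{-m\Delta_1/2}Z_L(m/2)$, which tends to zero by (5.1). For large $m$ there must therefore be an eigenvalue below $\Delta_1$, and hence below $M/L$.

To prove (I), fix $R$ with $c_0e^R\ge n_0e^{C_0}+1$. For large $\beta$ put $m=\lceil R/p(\beta)\rceil$, so that $\beta\le m\le2R/p(\beta)$. Choose $L$ as in (5.2), so that $Z_L(\beta)\ge c_0e^R$. By (2.6), the eigenvalues below $\Delta_1$ contribute at most $n_0e^{C_0}$ to $Z_L(\beta)$. The others therefore contribute at least one. For $0<b\le\beta-\beta_0$ it follows that
$$
e^{b\Delta_1}\le Z_L(\beta-b)\le c_0^{-1}\exp\left(2NR\,\frac{p(\beta-b)}{p(\beta)}\right).
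$$
Fix $b$ with $b\Delta_1+\log c_0\ge4NR$. Then $p(\beta)\le\frac12p(\beta-b)$ for all large $\beta$. Thus $p$ decays exponentially, and (2.1) gives (I) for some $\Delta\in(0,\Delta_1]$. We use this $\Delta$ in all three statements.

### 5.3 Proof of (III)

We show that a dilute gas of excitations with energy below $\Delta$ would contradict (I). Let $\Omega$ be the GNS vector of $\omega$ and $\alpha_t$ the dynamics. Suppose that $H_\omega$ has spectrum in $(0,\Delta)$.

Write $\hat f(E)=\int f(t)e^{iEt}dt$. There are a local operator $O$ and a function $f$ with $\hat f\in C_0^\infty(0,\Delta)$ such that $\xi=\hat f(H_\omega)O\Omega\ne0$. The operator $B=\int f(t)\alpha_t(O)\,dt$ satisfies $B\Omega=\xi$ and $B^*\Omega=0$. Put
$$
Q=BB^*(BB^*+\eta)^{-1}.
$$
Then $Q\Omega=0$, and for small $\eta>0$ we have $\langle\xi,H_\omega\xi\rangle<\Delta\langle\xi,Q\xi\rangle$.

Local operators form a core for the generator of $\alpha_t$ [6, Theorem 6.2.4]. The last inequality therefore survives if $\xi=(B+B^*)\Omega$ is replaced by $v\Omega$, for a suitable local self-adjoint $v$. Let $U=e^{i\varepsilon v}$. Expanding to second order in $\varepsilon$, we find $\varepsilon>0$ and $0<\Delta'<\Delta$ such that
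$$
0\le e:=\langle U\Omega,H_\omega U\Omega\rangle<\Delta'w,\qquad w:=\langle U\Omega,QU\Omega\rangle .
$$

By the Lieb–Robinson bound and the rapid decay of $f$, there are operators $0\le Q_r\le1$ on $[-r,r)$ with $\|Q-Q_r\|$ decaying faster than any power of $r$. For large $\beta$ put $\theta=e^{-\beta\Delta'}$. Choose a multiple $r$ of the period of $\omega$ such that $r\to\infty$, $r=e^{o(\beta)}$ and $\|Q-Q_r\|\le\theta^2$.

Divide the chain into blocks of length $2r$. In each block, independently, apply the translate of $U$ with probability $\theta$. The resulting state has energy $\theta e$ per block.

Now measure the translate of $\{Q_r,1-Q_r\}$ in each block. The first outcome has probability $w+o(1)$ if $U$ was applied there, and at most $\theta^2$ otherwise. The mutual information between choice and outcome is thus $(w+o(1))\theta\log(1/\theta)$. The choices are independent, so Holevo's bound shows that the entropy per block is at least this large. By the Gibbs variational principle,
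$$
2r\,p(\beta)\ge\beta\theta\,\big(\Delta'w-e-o(1)\big).
$$
Hence $p(\beta)\ge e^{-\beta\Delta'-o(\beta)}$, contrary to (I) and (2.1).

## 6 Gluing details

We now establish (A) and (B). Both follow by gluing copies of a stationary state into a long chain. Fact (A) is the dual form of a lower bound on the energy of stationary states, a relaxation studied in [13]. Fact (B) is a bound on entanglement by thermal entropy, of the type considered in [5, 9, 17, 21].

### 6.1 Gluing two states

Let $W$ consist of the sites $1,\dots,\ell$, where $\ell\ge3$. Let $\mathcal X$ and $\mathcal X'$ be finite-dimensional systems containing the sites $0$ and $\ell+1$ respectively. Put $H^+=\sum_{x=0}^{\ell}h_{x,x+1}$.

**Proposition 6.1.** *Let $\varphi$ and $\varphi'$ be pure states of $\mathcal XW$ and $W\mathcal X'$ which agree on $W$. There is a state $\rho$ of $\mathcal XW\mathcal X'$ which agrees with $\varphi$ on $\mathcal X$, agrees with $\varphi'$ on $\mathcal X'$, and satisfies*
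$$
\rho(H^+)\le e+C/\ell,\qquad e:=\sum_{x=0}^{\ell-1}\varphi(h_{x,x+1})+\varphi'(h_{\ell,\ell+1}).
$$

The proof uses a lemma about a ring with one arbitrary vertex. Consider $n-1\ge1$ ordinary sites, and a finite-dimensional *box* containing two further sites $0^+$ and $0^-$. For any self-adjoint $B$ on the box, set
$$
R=B+h_{0^+,1}+h_{1,2}+\dots+h_{n-1,0^-},
$$
acting on a space $\mathcal H$. For a permutation $\pi$ of $m$ objects, define $R_\pi$ on $\mathcal H^{\otimes m}$ as the sum of $m$ copies of $R$, except that the last bond of copy $j$ ends at the site $0^-$ of copy $\pi(j)$. We write $R^{(m)}$ when $\pi$ is a single cycle, and $\lambda_{\min}$ for the lowest eigenvalue.

**Lemma 6.2.** *Whatever the box and the operator $B$,*
$$
\inf_{m\ge2}\frac{\lambda_{\min}(R^{(m)})}m\le\lambda_{\min}(R)+\frac{16\pi q^2}{n}.
$$

*Proof of Proposition 6.1.* By the minimax theorem, the least value of $\rho(H^+)$ subject to the two marginal conditions is
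$$
\sup_{Y,Y'}\big[\lambda_{\min}(H^+-Y-Y')+\varphi(Y)+\varphi'(Y')\big], \tag{6.1}
$$
where $Y$ and $Y'$ are self-adjoint operators on $\mathcal X$ and $\mathcal X'$. Fix these operators. The states $\varphi$ and $\varphi'$ purify the same state of $W$. After adjoining ancillas, we may therefore identify $\mathcal X'$ unitarily with $\mathcal X$ so that $\varphi'=\varphi$.

Let the box consist of $\mathcal X$ and the two end sites of $W$, and put
$$
B=(h_{0,1}-Y)+(h_{\ell,\ell+1}-Y').
$$
The two brackets need not commute. With the internal bonds of $W$, this defines an operator $R$ as above, with $n=\ell-1$. Testing in the state $\varphi$ gives $\lambda_{\min}(R)\le e-\varphi(Y)-\varphi'(Y')$.

In $R^{(m)}$, with $m\ge2$, group the first bracket of copy $j$, the $n$ bonds of copy $j$, and the second bracket of copy $j+1$. The two brackets now act on different boxes, so each group is a copy of $H^+-Y-Y'$. Hence $R^{(m)}\ge m\lambda_{\min}(H^+-Y-Y')$. Lemma 6.2 now bounds (6.1) by $e+C/\ell$. ∎

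*Proof of Lemma 6.2.* Shift $B$ so that $\lambda_{\min}(R)=0$, and let $\psi$ be a normalised ground state vector. Suppose that $R^{(m)}\ge md$ for all $m\ge2$, where $d>0$. Testing with $\psi^{\otimes m}$ shows that $d\le2$. Define the entire functions
$$
f_m(\zeta)=\sum_\pi\operatorname{sgn}(\pi)\,\langle\psi^{\otimes m},e^{-\zeta R_\pi}\psi^{\otimes m}\rangle .
$$
If $\pi$ moves $j$ points then $R_\pi\ge jd$, and there are at most $m^j$ such permutations. Thus $|f_m|\le m!$ in the right half-plane, while at $b_m=2d^{-1}\log m$,
$$
|f_m(b_m)-1|\le\sum_{j\ge2}m^{-j}\le\tfrac12 . \tag{6.2}
$$

We next bound $f_m(it)$ using a continuous-time form of the quantum transfer matrix [20]. By complex conjugation it suffices to take $t>0$. Expanding the first factor in matrix units, write $h=\sum_{\nu=1}^{q^2}A_\nu\otimes A'_\nu$ with all factors of norm at most one. Let $\Gamma$ be the space of finite subsets of $[0,t]\times\{1,\dots,q^2\}$. Equip it with Lebesgue measure on the ordered times and counting measure on the labels, so that its total mass is $e^{q^2t}$.

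Expand $e^{-itR_\pi}$ in a Dyson series about the sum of the operators $B$. The result is an integral, over one element of $\Gamma$ for each bond, of a tensor product over the vertices. Here each box counts as a single vertex, numbered $0$.

The factor $M_x(\gamma,\gamma')$ at vertex $x$ is a time-ordered product. It contains $-iA'_\nu$ for each point of the incoming configuration $\gamma$, and $A_\nu$ for each point of the outgoing configuration $\gamma'$. At a box it also contains the unitary propagators of $B$. In every case $\|M_x(\gamma,\gamma')\|\le1$.

These kernels define operators $M_x$ on $L^2(\Gamma)\otimes\mathcal H$ with
$$
\|M_x\|_{\rm HS}^2\le e^{2q^2t}\dim\mathcal H .
$$
Let $\mathcal T$ be the compression of $M_0M_1\cdots M_{n-1}$ to $L^2(\Gamma)\otimes\psi$. It is of trace class, since $n\ge2$. A cycle of $\pi$ of length $j$ contributes the factor $\operatorname{Tr}\mathcal T^j$, and so
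$$
f_m(it)=m!\,\operatorname{Tr}\wedge^m\mathcal T .
$$
Exterior powers are multiplicative, and $\|\wedge^mM\|_{\rm HS}^2\le\|M\|_{\rm HS}^{2m}/m!$. Combining these observations with $|f_m|\le m!$, we obtain
$$
\log|f_m(it)|\le\log m!-\frac n2\Big(\log m!-m\log\dim\mathcal H-2q^2m|t|\Big)_+ . \tag{6.3}
$$

Since $f_m$ is bounded and analytic in the right half-plane, $\log|f_m(b_m)|$ is at most the Poisson integral of $\log|f_m(it)|$. Insert (6.2) and (6.3), substitute $t=\tau\log m$, divide by $\log m!$, and let $m\to\infty$. The dimension of $\mathcal H$ drops out, and dominated convergence gives
$$
1\ge\frac n2\int(1-2q^2|\tau|)_+\,\frac{2/d}{\pi(4/d^2+\tau^2)}\,d\tau\ge\frac n2\cdot\frac1{2q^2}\cdot\frac d{4\pi}.
$$
The last step uses $d\le2$. Thus $d\le16\pi q^2/n$. ∎

### 6.2 The energy and entropy of a glued chain

**Proposition 6.3.** *Let $\sigma$ be stationary on $3\ell$ sites, where $\ell\ge3$, and put $u=\sigma(h)$. Then $u\ge-C\ell^{-2}$ and, for every $\beta>0$,*
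$$
S_\sigma(3\ell)-S_\sigma(\ell)\le8\ell\left[p(\beta)+\beta\left(u+C\ell^{-2}\right)\right]. \tag{6.4}
$$

*Proof.* Divide the sites into consecutive blocks $W,A,W'$ of length $\ell$, and let $\varphi$ be a purification of $\sigma$ on $WAW'Z$. Since $S(AZ)=S(WW')$ and $S(Z)=S_\sigma(3\ell)$, the mutual informations in $\varphi$ satisfy
$$
I(A:Z)-I(W:W')=S_\sigma(3\ell)-S_\sigma(\ell). \tag{6.5}
$$

Apply Proposition 6.1 to two copies of $\varphi$, identifying the block $W'$ of the first with the block $W$ of the second. Call the identified block $V_1$. We obtain a state of
$$
(W_1A_1Z_1)\,V_1\,(A_2Z_2W_2')
$$
which agrees with $\varphi$ on each bracket. Any extension of a marginal of a pure state arises from a channel acting on the complementary system. Our state is therefore obtained from $\varphi$ by a channel $W'_1\to V_1A_2Z_2W'_2$.

Apply the same channel to $W'_2$, and continue in this way. By induction, each triple $A_jZ_jW_j'$ has the marginal of $\varphi$ when it is produced. Consequently each $A_jV_jA_{j+1}$ is in the same state as $A_1V_1A_2$. The chain
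$$
\mathcal C_m=A_1V_1A_2\cdots V_{m-1}A_m
$$
has $(2m-1)\ell$ sites and energy at most $m(2\ell u+C/\ell)+O(1)$ as $m\to\infty$. As the ground state energy density is zero, $u\ge-C\ell^{-2}$. The Gibbs variational principle also gives
$$
S(\mathcal C_m)\le2m\ell\left[p(\beta)+\beta\left(u+C\ell^{-2}\right)\right]+o(m). \tag{6.6}
$$

We now bound this entropy from below. Consider the stage at which $A_jZ_jW_j'$ has just been produced, and let $P_j$ denote all the other systems then present. The joint state extends the marginal of $\varphi$ on $AZW'$, so it arises from $\varphi$ by a channel $W\to P_j$. Since $A_{j+1}$ is produced from $W'_j$, data processing gives
$$
I(P_j:A_{j+1})\le I(P_j:W_j')\le I(W:W'). \tag{6.7}
$$

Let $\mathbf A$ and $\mathbf Z$ be the unions of the $A_j$ and of the $Z_j$ over even $j\le m$. For even $j$, let $O_j$ be the union of the $A_iZ_i$ over even $i<j$. This is contained in $P_{j-1}$. By the chain rule and strong subadditivity,
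$$
2S(\mathcal C_m)\ge I(\mathcal C_m:\mathbf Z)\ge I(\mathbf A:\mathbf Z)\ge\sum_{j\text{ even}}I(A_j:Z_j\,|\,O_j).
$$
Each summand is at least $I(A_j:Z_j)-I(A_j:O_j)$. By (6.5) and (6.7), this is at least $S_\sigma(3\ell)-S_\sigma(\ell)$. There are $\lfloor m/2\rfloor$ summands, and comparison with (6.6) proves (6.4). ∎

### 6.3 Proof of (A) and (B)

By the minimax theorem,
$$
\sup_a\lambda_{\min}(h_{1,2}+a\otimes1-1\otimes a)=\min\{\sigma(h):\sigma\text{ stationary on }r\text{ sites}\}.
$$
The right side is at least $-Cr^{-2}$. For $r\ge9$ this follows from Proposition 6.3 with $\ell=\lfloor r/3\rfloor$, and for smaller $r$ from $\|h\|\le1$. Any $C_0>C$ gives (A).

For (B), let $\beta_x$ be the unique positive solution of $p(\beta)=\beta/x^2$, where $x>0$. It increases with $x$. Since $\beta<\beta_x$ exactly when $x>\sqrt{\beta/p(\beta)}$, Tonelli's theorem, (2.1) and (2.2) give
$$
\int_0^\infty\frac{\beta_x}{x^2}\,dx=\int_0^\infty\sqrt{\frac{p(\beta)}\beta}\,d\beta<\infty . \tag{6.8}
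$$
Let $\sigma$ be as in (B). For $\ell\ge3$ and $3\ell\le n$, inequality (6.4) with $\beta=\beta_\ell$ yields
$$
S_\sigma(3\ell)-S_\sigma(\ell)\le C\Lambda\,\frac{\beta_\ell}\ell\le C\Lambda\int_\ell^{3\ell}\frac{\beta_x}{x^2}\,dx .
$$
Sum this over $\ell=r,3r,\dots$, ending at the value for which $3\ell\le n<9\ell$. By concavity, the remaining difference $S_\sigma(n)-S_\sigma(3\ell)$ is at most three times the last bound. Thus (2.5) holds with
$$
\vartheta(r)=C\int_r^\infty\frac{\beta_x}{x^2}\,dx ,
$$
which tends to zero by (6.8). This completes the proof of the theorem.

## 7 Conclusion

We have obtained a restriction on the low-temperature thermodynamics of every translation-invariant, finite-range quantum spin chain.

First, the entropy density is either exponentially small or makes the integral (2.2) diverge. In particular, whenever it obeys a law $T^{1/z}$, the exponent satisfies $z\ge1$.

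Second, in the former case the chain has a spectral gap, both on rings and in every periodic ground state. This justifies, in one dimension, the inference of a gap from an activated heat capacity, provided that there is no residual entropy.

Finally, we note the limits of the argument. It does not exclude an entropy of order $T/|\log T|^a$ with $0<a\le2$, and the lower bound (2.3) holds only along a sequence of temperatures. It also gives no numerical value for $\Delta$, because Proposition 4.1 rests on compactness. We leave open whether every gapless chain satisfies $s(T)\ge cT$ at all low temperatures.
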